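\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\be}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rc}{rc}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{exa}[thm]{Example}

\begin{document}

\title[Nuclear dimension and optimal comparison]{Nuclear dimension, optimal comparison\\ and the corona factorization property}
\author{Claude}
\date{Autonomous unpublished manuscript}

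\begin{abstract}
We show that in a separable $C^*$-algebra of nuclear dimension at most $n$, a strict tracial inequality and a rank gap of $\lfloor n/2\rfloor$ in irreducible representations force Cuntz subequivalence. It follows that linear growth of nuclear dimension suffices for the corona factorization property. Both the gap and the growth rate are optimal. We also show that, in the absence of elementary subquotients, strict comparison by traces implies almost divisibility.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\noindent
Regularity of a nuclear $C^*$-algebra can be expressed through finite nuclear dimension, through absorption of the Jiang--Su algebra $\Zh$, or through strict comparison. For separable, simple and nonelementary algebras these conditions are now known to be equivalent, as Toms and Winter had predicted; see \cite{EHSSTW}, \cite{OAI1} and \cite{Thi} for the last step. In general they differ, since comparison in a commutative algebra of finite nuclear dimension is already obstructed by characteristic classes. This paper determines how much comparison a bound on nuclear dimension provides.

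An early result of this kind concerns the corona factorization property, a weak form of comparison which originates in the theory of absorbing extensions. Ng and Winter \cite{NW} established it for $A\otimes\Kh$ when $A$ is separable, unital and of finite nuclear dimension, and no hereditary subalgebra of $A$ has a nonzero elementary quotient. Algebras satisfying the last condition are now called \emph{nowhere scattered} \cite{TV1}.

Their theorem has since been improved in two directions. Robert \cite{Rob1} removed the side conditions: nuclear dimension at most $n$ implies $n$-comparison, and hence the corona factorization property by work of Ortega, Perera and R{\o}rdam \cite{OPR}. For nowhere scattered algebras, a recent preprint of OpenAI \cite{OAI2} strengthens the conclusion to $\Zh$-stability, completing work of Winter \cite{Win} and of Robert and Tikuisis \cite{RT2}. The first result loses a factor $n+1$ in comparison, and the second does not apply once there is a single elementary subquotient. Our main result (Theorem~\ref{main}) has no side conditions, and its loss is additive and confined to finite ranks.

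\begin{thm}\label{introA}
Let $A$ be a separable $C^*$-algebra with $\dimnuc A\le n<\infty$, and let $a,b\in(A\otimes\Kh)_+$. Suppose that
\begin{enumerate}
\item[(i)] there is $\gamma<1$ with $d_\tau(a)\le\gamma\, d_\tau(b)$ for all lower semicontinuous traces $\tau$;
\item[(ii)] $\rank\pi(a)+\lfloor n/2\rfloor\le\rank\pi(b)$ for every irreducible representation $\pi$ of $A\otimes\Kh$ with $\pi(a)\neq0$.
\end{enumerate}
Then $a$ is Cuntz subequivalent to $b$.
\end{thm}

The gap $\lfloor n/2\rfloor$ is the classical one for vector bundles. It cannot be lowered for any $n\ge4$, and for $n\le3$ condition (ii) follows from (i). Results of this form were known for commutative and for recursive subhomogeneous algebras, see \cite{RT1} and \cite{Tom}. The theorem improves Robert's $n$-comparison to $\lfloor n/4\rfloor$-comparison, which is optimal; in particular, nuclear dimension at most three implies strict comparison. It also gives the optimal bound for the radius of comparison (Corollary~\ref{optimal}).

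Because the loss is additive, the dimension may be allowed to grow with the matrix size. This takes the theorems of Ng--Winter and Robert beyond finite nuclear dimension. Write $k(B)\in\N\cup\{\infty\}$ for the least dimension of an irreducible representation of $B$.

\begin{thm}\label{introB}
Let $A$ be separable and unital, and let $C\in\N$. Suppose that $A$ is locally approximated by unital subalgebras $B$ of finite nuclear dimension with $\dimnuc B\le C\cdot k(B)$. Then $A\otimes\Kh$ has the corona factorization property.

This fails, even for simple AH algebras, if $C\cdot k$ is replaced by any function $\rho(k)$ with $\rho(k)/k\to\infty$.
\end{thm}

Theorem~\ref{cfp-thm} also covers nonunital algebras. In the simple case, Theorem~\ref{introA} has a further consequence: a simple unital algebra with locally finite nuclear dimension and no tracial state is purely infinite. Hence R{\o}rdam's nuclear algebra with a finite and an infinite projection \cite{Ror1} does not have locally finite nuclear dimension. The existence of a nuclear algebra without this property was left open in \cite{Win}.

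Our method also gives a converse for the class of algebras considered in \cite{NW}.

\begin{thm}\label{introC}
Let $A$ be separable, exact and nowhere scattered. If $\Cu(A)$ is almost unperforated, then it is almost divisible. If $A$ is moreover nuclear, then finite nuclear dimension, $\Zh$-stability and almost unperforation of $\Cu(A)$ are equivalent.
\end{thm}

Thiel \cite{Thi} proved the first statement assuming the Global Glimm Property. That assumption is strictly stronger than nowhere scatteredness, by Example~\ref{glimm}. The second statement is the Toms--Winter conjecture without simplicity and without a divisibility hypothesis. It follows from the first together with the main theorems of the preprints \cite{OAI1} and \cite{OAI2}, on which nothing else in this paper depends.

The proof of Theorem~\ref{introA} first establishes comparison up to a constant factor. Here we follow the strategy of \cite{RT2}, where purely infinite quotients had to be excluded; a general position argument removes that restriction. The factor is then eliminated by cutting $a$ into small pieces. The principle that divisibility upgrades a coarse form of comparison is due to Antoine, Perera, Thiel and Vilalta \cite{APTV}. We need a quantitative version relative to an ideal, for which we use a rank approximation from \cite{Thi} and \cite{OAI1}.

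Section~\ref{prelim} collects facts about the Cuntz semigroup. Section~\ref{cfp} recalls the corona factorization property and shows that superlinear growth does not imply it. Section~\ref{dimension} contains the general position arguments, and Section~\ref{small} the passage from coarse to sharp comparison. The main result and its consequences are proved in Section~\ref{result}.

\section{Preliminaries}\label{prelim}

\begin{ntn}
The $C^*$-algebras $A$, $B$, $D$ below are separable, and ideals are closed and two-sided. We put $\her(a)=\overline{aAa}$. We write $\precsim$ for Cuntz subequivalence, $[a]\in\Cu(A)$ for the class of $a\in(A\otimes\Kh)_+$, and $\ll$ for compact containment. Thus $x\ll[a]$ means that $x\le[(a-\eps)_+]$ for some $\eps>0$. With $\infty y=\sup_k ky$, we have $[a]\le\infty[b]$ if and only if $a$ lies in the ideal generated by $b$.

A \emph{trace} is a lower semicontinuous trace $A_+\to[0,\infty]$, extended to $A\otimes\Kh$. For $x=[a]$ we set $\hat x(\tau)=d_\tau(a)=\lim_k\tau(a^{1/k})$. Inequalities between such functions are meant to hold at all traces. Testing on traces with values in $\{0,\infty\}$ shows that $\hat x\le C\hat y$ implies $x\le\infty y$. For an irreducible representation $\pi$ we put $\rk_\pi x=\rank\pi(a)=\hat x(\mathrm{Tr}\circ\pi)$.

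On the spectrum, the functions $\pi\mapsto\rk_\pi x$ and $\pi\mapsto\|\pi(a)\|$ are lower semicontinuous, and $\{\pi:\|\pi(a)\|\ge\eps\}$ is compact for $\eps>0$; see \cite[Chapter~3]{Dix}.
\end{ntn}

\begin{rems}\label{facts}
We use the following standard facts, cf.\ \cite{KR1} and \cite{APT}.

(i) If $\|a-b\|<\eps$, then $(a-\eps)_+\precsim b$. Let $g\ge0$ be continuous and zero near $0$. If $a\precsim b$, then $g(a)=v^*v$ for some $v=b^{1/2}z$, so that $vv^*\in\her(b)$. If $[a]\le M[b]$, then $g(a)=\sum_{i=1}^Mv_i^*v_i$ with $v_iv_i^*\in\her(b)$.

(ii) We have $[(v^*v-\eps)_+]=[(vv^*-\eps)_+]$. For positive $a,b,c$, the inequality $a\le b+\eps$ implies $(a-\eps)_+\precsim b$. Hence $a\le b+c$ implies $(a-\eps)_+\precsim(b-\eps)_+\oplus c$.

(iii) If $x+s\le y$, $x'\ll x$ and $s'\ll s$, then there is $y_1\ge s'$ with $x'+y_1\le y\le x+y_1$. This is axiom (O5) of \cite[Chapter~4]{APT}.

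(iv) If $A$ is exact, $x'\ll x$, and $\hat x\le\gamma\hat y$ with $\gamma<1$, then $(k+1)x'\le ky$ for some $k$. See \cite[Section~2.2]{Rob2}; for exact $A$ all functionals on $\Cu(A)$ come from traces \cite[Section~4]{ERS}.

(v) Suppose that $\sum_i[c_i]\le\sum_j[d_j]$ (finite sums) and $\eps>0$. Then there is $\delta>0$ such that $\sum_i[(c_i'-\eps)_+]\le\sum_j[(d_j'-\delta)_+]$ in $\Cu(B)$, whenever the subalgebra $B\subset A$ approximates a suitable finite set well enough and $c_i',d_j'\in(B\otimes\Kh)_+$ are close enough to $c_i,d_j$. To see this, approximate an element which nearly implements the subequivalence, and use (i).
\end{rems}

The next lemma allows us to subtract even at traces which take infinite values.

\begin{lem}\label{subtract}
Suppose that $x+s\le y$, $x\le\infty s$ and $x'\ll x$. Then there are $y_1$ and $M\in\N$ with
\[
x'+y_1\le y,\qquad y\le x+y_1,\qquad y\le My_1 .
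\]
If $\hat x\le\lambda\hat y$ with $\lambda<1$, the last two inequalities imply $\hat y_1\ge(1-\lambda)\hat y$.
\end{lem}

\begin{proof}
Choose $x'\ll x''\ll x$, and then $s'\ll s$ and $M$ with $x''\le(M-1)s'$. Apply \ref{facts}(iii) to $x''+s\le y$. The final assertion follows by subtraction where $\hat y$ is finite, and from $y\le My_1$ where it is infinite.
\end{proof}

The following is due to Thiel \cite{Thi} and, for simple algebras, also to \cite{OAI1}. We include the short proof.

\begin{lem}\label{ranks}
Suppose that $[(a-\eps)_+]\le\infty e$, and let $g\ge0$ be continuous and zero on $[0,2\eps]$. Then there are $z'\ll z$ in $\Cu(A)$ such that, for all traces $\tau$,
\[
\hat z(\tau)\le\tau(g(a))\le\hat z'(\tau)+2\hat e(\tau).
\]
\end{lem}

\begin{proof}
Let $e=[b]$. As $[(a-3\eps/2)_+]\le Me$ for some $M$, we can write $g(a)=\sum_iv_i^*v_i$ with $c:=\sum_iv_iv_i^*\in\her(b)$. Then $\tau(c)=\tau(g(a))$. From $c=\sum_{j\ge0}\min\{1,(c-j)_+\}$ we obtain
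\[
\sum_{j\ge1}d_\tau((c-j)_+)\le\tau(c)\le\sum_{j\ge0}d_\tau((c-j)_+).
\]
These sums are finite sums. Take $z=\sum_{j\ge1}[(c-j)_+]$ and $z'=\sum_{j\ge2}[(c-j)_+]$.
\end{proof}

\begin{dfn}\label{def-comp}
$A$ has \emph{$m$-comparison} if $x\le y_0+\dots+y_m$ whenever for each $i$ there is $k$ with $(k+1)x\le ky_i$. The case $m=0$ is almost unperforation.

$A$ has \emph{comparison with constant $\alpha\ge1$} if $\alpha\hat x\le\hat y$ implies $x\le y$. This is a tracial variant of a notion from \cite{KR2}. It passes to $A\otimes\Kh$ and to hereditary subalgebras.
\end{dfn}

\section{The corona factorization property}\label{cfp}

\noindent
We recall the corona factorization property and its description in the Cuntz semigroup. We then introduce our growth condition and show that it cannot be relaxed.

\begin{dfn}
A stable $C^*$-algebra $B$ has the \emph{corona factorization property} if all full projections of $\mathcal M(B)$ are Murray--von Neumann equivalent to the unit.
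\end{dfn}

An increasing sequence $(x_i)$ in $\Cu(A)$ is \emph{full} if, whenever $w'\ll w$, we have $w'\le Mx_i$ for some $M$ and $i$. The next result is from \cite[Section~5]{OPR}.

\begin{prop}\label{criterion}
$A\otimes\Kh$ has the corona factorization property if and only if the following holds in $\Cu(A)$. If $(x_i)$ is full, $m\in\N$, $x_i\le my_i$ for all $i$, and $x'\ll x_1$, then $x'\le y_1+\dots+y_k$ for some $k$.
\end{prop}

\begin{dfn}\label{growth}
$A$ has \emph{linear dimension growth} if for each $a\in A_+$ there are $u\in A_+$ and $C\in\N$ with the following property. Given a finite set $\mathcal F\subset A$ and $\delta>0$, there are a subalgebra $B$ of finite nuclear dimension which contains $\mathcal F$ up to $\delta$, and $a',u'\in B_+$ within $\delta$ of $a,u$, such that
\[
\dimnuc B\le C\cdot\rank\pi((u'-1)_+)
\]
for every irreducible representation $\pi$ of $B$ with $\|\pi(a')\|>1$.
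\end{dfn}

Algebras of finite nuclear dimension satisfy this with $u=a$ and $B=A$. The algebras in the first part of Theorem~\ref{introB} satisfy it with $u=u'=2\cdot\be$. The second part of that theorem is the next proposition, whose proof uses the Euler class technique of Villadsen \cite{Vil} and R{\o}rdam \cite{Ror1}.

\begin{prop}\label{superlinear}
Let $\rho:\N\to[0,\infty)$ satisfy $\rho(k)/k\to\infty$. There is a simple unital inductive limit $A$ of $2^j$-homogeneous algebras $A_j$, with $\dimnuc A_j\le\rho(2^j)$, such that $A\otimes\Kh$ does not have the corona factorization property.
\end{prop}

\begin{proof}
Choose an infinite set $S\subset\{1,2,\dots\}$ so sparse that $s_j:=|S\cap[1,j]|$ satisfies $4s_j2^j\le\rho(2^j)$ for all $j\ge0$. Let $X_0$ be a point, and put
\[
X_j=X_{j-1}\times\mathbb{CP}^{\,s_{j-1}2^{j-1}}\times Z_j ,
\]
where $Z_j=(S^2)^{2^j}$ for $j\in S$, and $Z_j$ is a point otherwise. Then $\dim X_j\le4s_j2^j$. Let $L_j$ be the tautological line bundle on the new projective space, and let $H_{j,1},\dots,H_{j,2^j}$ be the Hopf bundles on the new spheres. We suppress pullbacks, and we identify bundles with projections.

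Choose points $\xi_j\in X_j$ such that, for each $i$, the images of the $\xi_j$ with $j\ge i$ are dense in $X_i$. Map $C(X_{j-1})\otimes\Kh$ to $C(X_j)\otimes\Kh$ by $a\mapsto a\oplus(a(\xi_{j-1})\otimes L_j)$. Let $p_j$ be the image of a rank one projection over $X_0$, and let $A_j$ be the corner given by $p_j$. The limit $A$ is unital. It is simple, since every nonzero element of $A_i$ is eventually nonzero at every point.

Write $p_l=\bigoplus_{r=1}^{2^l}\Lambda_{l,r}$, where $\Lambda_{l,1}$ is a trivial line bundle and each other summand is one of $L_1,\dots,L_l$. For $l\in S$ put $q_l=\bigoplus_r\Lambda_{l,r}\otimes H_{l,r}$. The bundle $H_{l,r}\oplus H_{l,r}$ has a trivial line subbundle, so $[\be_A]\le2[q_l]$.

At stage $j$, the sum of the images of the $q_l$ with $l\in S$, $l\le j$, has Euler class
\[
\prod_{l\in S,\,l\le j}\ \prod_r\big(c_1(\Lambda_{l,r})+c_1(H_{l,r})\big)\cdot\prod_{i=1}^jc_1(L_i)^{s_{i-1}2^{i-1}} .
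\]
The last product annihilates every $c_1(\Lambda_{l,r})$, so this class generates the top cohomology of $X_j$. The sum therefore contains no trivial line bundle and does not dominate $p_j$. A subequivalence of projections in the limit would hold at a finite stage. Hence no finite sum of distinct $[q_l]$ dominates $[\be_A]$, and the condition of \ref{criterion} fails for $x'=x_i=[\be_A]$.
\end{proof}

\section{Nuclear dimension and general position}\label{dimension}

\noindent
On a space of dimension $n$, any $n+1$ functions can be perturbed so as to have no common zero. In this section we prove a noncommutative version of this fact and deduce comparison with a constant.

\begin{dfn}[{\cite{WZ2}}]\label{def-dim}
We have $\dimnuc A\le n$ if there are finite-dimensional algebras $F_\lambda^{(i)}$, c.p.c.\ maps $\psi^{(i)}_\lambda:A\to F^{(i)}_\lambda$ and c.p.c.\ order zero maps $\varphi^{(i)}_\lambda:F^{(i)}_\lambda\to A$, for $0\le i\le n$ and $\lambda\in\N$, such that the maps $\theta^{(i)}_\lambda=\varphi^{(i)}_\lambda\psi^{(i)}_\lambda$ satisfy $\sum_i\theta^{(i)}_\lambda(a)\to a$ for all $a\in A$.
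\end{dfn}

\begin{rems}\label{dim-facts}
(i) The bound $\dimnuc\le n$ passes to quotients, hereditary subalgebras and stabilizations, and $\dimnuc C(X,M_k)=\dim X$ for compact metrizable $X$ \cite[Section~2]{WZ2}. We may and do assume that $\|\psi^{(i)}_\lambda(a)\psi^{(i)}_\lambda(b)\|\to0$ for orthogonal $a,b\in A_+$ \cite[Proposition~3.2]{WZ2}. An order zero map is the product of a $*$-homomorphism and a commuting positive element \cite{WZ1}. In particular, $\varphi(s)\varphi(t)=\varphi(\be)\varphi(st)$ when the domain is unital.

(ii) For $a,b\in A$ we have
\begin{equation}\label{module}
\|\theta^{(i)}_\lambda(ab)-\theta^{(i)}_\lambda(a)b\|\to0,\qquad\|\theta^{(i)}_\lambda(ab)-a\theta^{(i)}_\lambda(b)\|\to0 .
\end{equation}
Indeed, represent $\ell^\infty(A)/c_0(A)$ faithfully, and write the induced maps in Stinespring form $V_i^*\rho_i(\cdot)V_i$. They add up to the inclusion of $A$. Expanding shows that the operators $T_i=\rho_i(ab)V_i-\rho_i(a)V_ib$ satisfy $\sum_iT_i^*T_i=0$. So $V_i^*T_i=0$, which is the first statement. The second follows by taking adjoints.

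(iii) By \cite{Rob1}, $\dimnuc A\le n$ implies $n$-comparison. In view of \ref{facts}(iv), this gives
\begin{equation}\label{robert}
2\hat x\le\hat y_i\ \text{ for }i=0,\dots,n\quad\Longrightarrow\quad x\le y_0+\dots+y_n .
\end{equation}
\end{rems}

\begin{lem}\label{position}
Suppose that $\dimnuc B\le n$. Let $f\in B_+$ be a contraction, $x_0,\dots,x_n\in B$ and $\sigma>0$. Then there are $k_0,\dots,k_n\in\her(f)$ of norm at most $\sigma$ such that every representation $\pi$ with $\|\pi(f)\|\ge1/2$ satisfies $\pi(x_i+k_i)\ne0$ for some $i$.
\end{lem}

\begin{proof}
Fix $i$ and $\lambda$, and omit them from the notation for the maps. Let $s$ run over the matrix summands of $F^{(i)}_\lambda$, and let $\psi_s$ be the components of $\psi$. Put $\mu_s=\|\psi_s(f)\|$, and choose rank one projections $p_s$ with $\psi_s(f)p_s=\mu_sp_s$. The elements $e_s=\varphi(p_s)$ are pairwise orthogonal positive contractions. With $p=\sum_sp_s$, set
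\[
w_i=\sum_s\mu_se_s^2=\theta(f)\varphi(p)=\varphi(p)\theta(f).
\]
Write $p_s\psi_s(f)\psi_s(x_if)p_s=\nu_s\zeta_sp_s$ with $\nu_s\ge0$ and $|\zeta_s|=1$, and define
\[
k_i'=\sigma\sum_s\zeta_s\mu_se_s^2,\qquad t_i=\sum_s\zeta_s\big(\nu_se_s^4+\sigma\mu_s^3e_s^6\big).
\]
We have $\varphi(p)\theta(f)\theta(x_if)\varphi(p)=\sum_s\nu_s\zeta_se_s^4$. So \eqref{module} shows that
\[
\|w_i(x_i+k_i')w_i-t_i\|\to0\quad\text{as }\lambda\to\infty .
\]
For any representation $\pi$ we have $\|\pi(\theta(f))\|=\max_s\mu_s\|\pi(e_s)\|$, and therefore $\|\pi(t_i)\|\ge\sigma\|\pi(\theta(f))\|^6$. Once $\|\sum_i\theta^{(i)}_\lambda(f)-f\|<1/6$, it follows that
\[
\max_i\|\pi(t_i)\|\ge\sigma(3n+3)^{-6}\quad\text{whenever }\|\pi(f)\|\ge1/2 .
\]
This bound does not depend on $\lambda$.

Finally, $k_i'/\sigma$ is the product of $\theta(f)$ and a contraction commuting with it. By \eqref{module}, $\limsup_\lambda\|k_i'-f^{1/j}k_i'f^{1/j}\|\le2\sigma\|f-f^{1+1/j}\|$. Choosing first $j$ and then $\lambda$ large, we may take $k_i=f^{1/j}k_i'f^{1/j}$.
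\end{proof}

\begin{dfn}\label{def-frame}
An \emph{$m$-frame} in $B$ consists of positive contractions $c,f$ and elements $u,v_0,\dots,v_m$ such that
\[
cf=f,\qquad u^*u=v_i^*v_i=c,\qquad u^*v_i=0,\qquad v_i^*v_j=0\quad(i\ne j).
\]
Its \emph{perturbations} are the elements $d+d^*$, where $d=\sum_iuk_iv_i^*$ and $k_i\in\her(f)$. For $h\in B$ they satisfy
\begin{equation}\label{coordinates}
u^*(h+d+d^*)v_i=u^*hv_i+k_i .
\end{equation}
\end{dfn}

\begin{lem}\label{frames}
Let $\pi$ be a factor representation of $B$, and let $p,q$ be orthogonal positive elements of the unitization. Suppose that $\pi(p)\ne0$ and that $\pi(\overline{qBq})$ contains $m+1$ nonzero pairwise orthogonal positive elements. Then there is an $m$-frame with $u\in\overline{pB}$, $v_i\in\overline{qB}$ and $\|\pi(f)\|=1$. If $\pi$ is the GNS representation of a tracial state $\tau$, we can also arrange that $2\tau(f^2)>\tau(c)$.
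\end{lem}

\begin{proof}
Some positive element of $\overline{qBq}$ has an image with at least $m+1$ nonzero spectral values. Functional calculus gives pairwise orthogonal positive elements $q_0,\dots,q_m\in\overline{qBq}$ outside $\ker\pi$. Since $\ker\pi$ is prime, there is $z=pb_0q_0b_1q_1\cdots b_mq_m$ with $b_i\in B$ and $\pi(z)\ne0$. Then $w=z^*z$ is Cuntz below each $q_i$, and is equivalent to $zz^*\in\overline{pBp}$.

Choose $0<s<\|\pi(w)\|$. In the tracial case, choose it not to be an atom of the spectral distribution of $w$. For small $\delta>0$ put $c=g_1(w)$ and $f=g_2(w)$, where $g_1$ and $g_2$ rise linearly from $0$ to $1$ on $[s-\delta,s]$ and $[s,s+\delta]$, respectively, and are constant on either side. Now \ref{facts}(i) supplies $u$ and the $v_i$. As $\delta\to0$, both $\tau(c)$ and $\tau(f^2)$ tend to $d_\tau((w-s)_+)>0$.
\end{proof}

For irreducible $\pi$, the hypothesis on $q$ holds if $\rank\pi(q)\ge m+1$, and suitable $p,q$ exist if $\dim\pi\ge m+2$; both statements follow from Kadison's transitivity theorem. For $\pi$ of type $\mathrm{II}_1$, the hypothesis on $q$ holds if $\pi(q)\neq0$, and suitable $p,q$ always exist.

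\begin{prop}\label{split}
Suppose that $\dimnuc B\le n$ and that all irreducible representations of $B$ have dimension at least $2n+2$. Given $a\in B_+$ and $\eps>0$, there is a self-adjoint $h\in B$ with $[(a-\eps)_+]\le\infty[h_+]$ and $[(a-\eps)_+]\le\infty[h_-]$.
\end{prop}

\begin{proof}
Let $\Omega$ be the compact set of irreducible representations with $\|\pi(a)\|\ge\eps$. We need $h$ such that $\pi(h_+)\neq0\neq\pi(h_-)$ for all $\pi\in\Omega$.

Call a self-adjoint $h$ \emph{generic} for an $n$-frame if $\max_i\|\pi(u^*hv_i)\|>0$ for all irreducible $\pi$ with $\|\pi(f)\|\ge1/2$. For such $\pi$ the operator $\pi(h)$ is not a scalar, since $u^*v_i=0$. By compactness and lower semicontinuity, being generic is an open condition on $h$. By \ref{position} and \eqref{coordinates}, it can be achieved by adding an arbitrarily small perturbation of the frame.

Suppose that for each $\pi\in\Omega$ we are given an $n$-frame with $\|\pi(f)\|=1$. Finitely many of the open sets $\{\pi':\|\pi'(f)\|>1/2\}$ cover $\Omega$. Starting from $0$ and treating the corresponding frames in turn, we obtain a finite sum of their perturbations which is nonscalar in every $\pi\in\Omega$.

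We use this twice. With arbitrary frames from \ref{frames}, it gives a self-adjoint $h_0$ which is nonscalar on $\Omega$. Put $p_t=(t-h_0)_+$ and $q_t=(h_0-t)_+$. For $\pi\in\Omega$, choose $t$ strictly between the extreme spectral values of $\pi(h_0)$ and not an eigenvalue; this is possible because $\pi$ acts on a separable space. Then $\pi(p_t)$ and $\pi(q_t)$ are nonzero, and one of them has rank at least $n+1$. So \ref{frames} gives an $n$-frame with $\|\pi(f)\|=1$ whose perturbations have the form $x+x^*$ with $x\in\overline{p_tBq_t}$.

With these frames we obtain $h=x+x^*$, nonzero in every $\pi\in\Omega$, where $x=\sum_{j=1}^Mx_j$ and $x_j\in\overline{p_{t_j}Bq_{t_j}}$. As $x_jx_l=0$ unless $t_j<t_l$, we have $x^{M+1}=0$.

Suppose that $\pi(h)$ is positive or negative for some $\pi\in\Omega$, and put $T=\pi(x)$. If $T\xi=0$, then $\langle\pi(h)\xi,\xi\rangle=0$, so $T^*\xi=\pi(h)\xi=0$. Thus $\ker T$ is orthogonal to the range of $T$, and $\ker T^2=\ker T$. Since $T$ is nilpotent, $T=0$. This contradicts $\pi(h)\ne0$.
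\end{proof}

\begin{prop}\label{coarse}
If $\dimnuc A\le n$, then $A$ has comparison with constant $2(n+3)(n+1)^3$.
\end{prop}

\begin{proof}
We may assume that $A$ is stable. Put $\ell=2n+2$ and $C=\ell(n+1)^2$.

\emph{Step 1. If $x'\ll x$ and $2C\hat x\le\hat y$, there are $z'\ll z$ with $z\le y$, $z\le Cx$ and $\ell\hat x'\le\hat z'$.}

Write $\ell(n+1)x=[a]$ and $y=[b]$, and choose $\eps$ with $\ell(n+1)x'\ll[(a-\eps)_+]$. By \eqref{robert} we have $[a]\le(n+1)y$. So $(a-\eps)_+=\sum_{i=0}^nv_i^*v_i$ with $v_iv_i^*\in\her(b)$. The class $z=[\sum_iv_iv_i^*]$ satisfies $z\le y$, $z\le(n+1)[a]=Cx$ and $[(a-\eps)_+]\le(n+1)z$. Hence $\ell(n+1)x'\le(n+1)z'$ for some $z'\ll z$.

\emph{Step 2. If $x'\ll x$ and $K\hat x\le\hat y$ with $K\ge3C$, there are $z,y'$ with $z+y'\le y$, $2\hat x'\le\hat z$ and $(K-C)\hat x\le\hat y'$.}

Choose $x'\ll x_1\ll x_2\ll x_3\ll x$. Step 1 gives $z_1=[c]$ with $z_1\le y$, $z_1\le Cx$ and $\ell\hat x_3\le\hat z_1$. Let $J$ be the ideal generated by $x_3$. Then $\her(c)\cap J$ is a full hereditary subalgebra of $J$. Its irreducible representations have the dimensions $\rk_\pi z_1$ with $\pi(J)\ne0$, and these are at least $\ell$. By \ref{split}, it contains a self-adjoint $h$ with $x_2\le\infty[h_\pm]$.

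Intersect $\her(h_\pm)$ with the ideal generated by $x_2$, and let $s_\pm$ be the classes of strictly positive elements of these intersections. Then $s_++s_-\le z_1$ and $\infty s_\pm=\infty x_2$. Choose $s\ll s_+$ with $x_1\le\infty s$. Lemma~\ref{subtract}, applied to $s_++s_-\le y$, gives $y_1$ with
\[
s+y_1\le y,\qquad\hat y_1\ge(1-C/K)\hat y\ge2C\hat x .
\]
By Step 1 there are $z\ll z_2\le y_1$ with $z_2\le Cx_1$ and $2\hat x'\le\hat z$. Now $z_2+s\le y$ and $z_2\le\infty s$. A second application of \ref{subtract} gives $y'$ with $z+y'\le y$ and $\hat y'\ge(1-C/K)\hat y\ge(K-C)\hat x$.

\emph{Step 3.} Let $(n+3)C\hat x\le\hat y$ and $x'\ll x$. Applying Step 2 a total of $n+1$ times, we find $w_0+\dots+w_n\le y$ with $2\hat x'\le\hat w_i$ for all $i$. Then $x'\le y$ by \eqref{robert}, and so $x\le y$.
\end{proof}

For finite-dimensional representations, general position gives the exact bound. The next result is a variant of the comparison theorems in \cite{RT1} and \cite{Tom}.

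\begin{prop}\label{subhom}
Suppose that $\dimnuc D\le n$ and that all irreducible representations of $D$ are finite-dimensional. Let $a,b\in D_+$ satisfy $\rank\pi(a)+\lfloor n/2\rfloor\le\rank\pi(b)$ for all irreducible $\pi$ with $\pi(a)\ne0$. Then $a\precsim b$.
\end{prop}

\begin{proof}
The irreducible representations of dimension $k$ form the spectrum of a homogeneous subquotient. This is the section algebra of a locally trivial $M_k$-bundle over a second countable, locally compact Hausdorff space. The subset on which $a$ and $b$ have given ranks $r\ge1$ and $s$ is locally closed, and on it their support projections are continuous.

Hence $\{\pi:\pi(a)\ne0\}$ is a countable union of compact metrizable sets $X$ on which $k,r,s$ are constant, and over which the $M_k$-bundle and the two range bundles are trivial. For each $X$, restriction is a surjection $D\to C(X,M_k)$, so $\dim X\le n$. It maps the Banach space $E=\overline{bDa}$ onto $C(X,M_{s\times r})$, the space of bundle maps from the range of $a$ to the range of $b$.

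The noninjective $s\times r$ matrices form a finite union of submanifolds of real codimension at least $2(s-r+1)>n$. A map $X\to M_{s\times r}$ can be approximated by one which factors through a piecewise linear map on a polyhedron of dimension at most $n$. By Sard's theorem, almost every translate of the latter misses these submanifolds. So the pointwise injective maps are open and dense in $C(X,M_{s\times r})$. By the open mapping theorem, their preimage is open and dense in $E$.

Baire's theorem now gives $v\in E$ such that $\pi(v)$ is injective on the range of $\pi(a)$ for every irreducible $\pi$. No pure state of $\her(a)$ vanishes on $v^*v$, so $v^*v$ is strictly positive in $\her(a)$. Therefore $[a]=[v^*v]=[vv^*]\le[b]$.
\end{proof}

\section{Small elements and sharp comparison}\label{small}

\noindent
In this section we remove the constant from comparison. This requires elements of small rank which generate large ideals, and we give two constructions of them. Throughout the section $A$ is stable.

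\begin{dfn}\label{def-thin}
Let $\eta>0$ and $y\in\Cu(A)$. An ideal $I\subset A$ is \emph{$\eta$-thin relative to $y$} if for all $r\in I_+$ and $\eps>0$ there is $e\in\Cu(A)$ with $[(r-\eps)_+]\le\infty e$ and $\hat e\le\eta\hat y$.
\end{dfn}

This is a quantitative form of the tracial Global Glimm Property of \cite{Thi}. The first construction adapts the argument for large matrix sizes in \cite[Section~3]{WZ2}.

\begin{prop}\label{thin-dim}
Suppose that $\dimnuc A\le n$, and that $\rk_\pi y\ge N$ for every irreducible $\pi$ with $\pi(I)\ne0$. Then $I$ is $(n+1)/N$-thin relative to $y$.
\end{prop}

\begin{proof}
Let $y=[b]$, $r\in I_+$ and $\eps>0$. We may assume that $b$ and $r$ are contractions. Put $\sigma=\eps/(n+2)$. Call a matrix summand $s$ of $F^{(i)}_\lambda$ \emph{large} if $\|\psi_s(r)\|>\sigma$.

We claim that there is $\kappa>0$ such that, for all sufficiently large $\lambda$ and all large $s$, the matrix $\psi_s(b)$ has at least $N$ eigenvalues $\ge\kappa$, counted with multiplicity. Otherwise, an ultraproduct of offending components $\psi_s$, with $\kappa\to0$ and $\lambda\to\infty$, is an order zero map $\Psi:A\to\mathcal B(H)$ with $\Psi(r)\neq0$ and $\rank\Psi(b)<N$. On $\overline{\Psi(A)H}$ we have $\Psi=h\rho(\cdot)$, where $\rho$ is a representation and $h$ is positive, injective and commutes with $\rho(A)$. So $\rho(r)\ne0$ and $\rank\rho(b)<N$.

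Take an irreducible representation of $\rho(A)$ which does not vanish on $\rho(r)$. Either it annihilates the compact operators in $\rho(A)$, or it is contained in the identity representation. In both cases the image of $b$ has rank less than $N$. This contradicts the hypothesis and proves the claim.

Fix such a $\lambda$ with $\|\sum_i\theta^{(i)}(r)-r\|<\sigma$ and $\|\sum_i\theta^{(i)}(b)-b\|<\kappa\sigma$. Let $e_s$ be the image under $\varphi^{(i)}$ of a rank one projection in the summand $s$. Let $e^{(i)}$ be the sum of the classes $[(e_s-\sigma)_+]$ over the large summands of $F^{(i)}_\lambda$. Diagonalizing $\psi_s(r)$ and $\psi_s(b)$, and using $\theta^{(i)}(b)\le b+\kappa\sigma$, we obtain
\[
[(\theta^{(i)}(r)-\sigma)_+]\le\infty e^{(i)},\qquad Ne^{(i)}\le[(\theta^{(i)}(b)-\kappa\sigma)_+]\le y .
\]
Since $\|r-\sum_i(\theta^{(i)}(r)-\sigma)_+\|<\eps$, the class $e=\sum_ie^{(i)}$ is as required.
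\end{proof}

The second construction is needed only for Theorem~\ref{introC}. It rests on a tracial analogue of Lemma~\ref{position}, in which comparison takes the place of dimension.

\begin{lem}\label{tracial-position}
Suppose that $B$ has comparison with constant $\alpha$, and let $m\ge4\alpha+1$. Let $c,f\in B_+$ be contractions with $cf=f$, and let $x_0,\dots,x_m\in B$ and $\sigma>0$. Then there are $k_0,\dots,k_m\in\her(f)$ of norm at most $2\sigma$ with the following property. If $\tau$ is a bounded trace with $2\tau(f^2)>\tau(c)$, then its GNS representation satisfies $\pi_\tau(x_i+k_i)\ne0$ for some $i$.
\end{lem}

\begin{proof}
Let $x$ be the row $(x_0,\dots,x_m)$. Put $G=f\otimes\be_{m+1}$ and
\[
T=G^2-\sigma^{-2}Gx^*xG,\qquad w=T_+\in M_{m+1}(\her(f)),\qquad t=\sum_iw_{ii}\in\her(f).
\]
Then $w$ is a contraction. Also $[GwG]=[w]$, since $G$ is strictly positive in $M_{m+1}(\her(f))$. The inequality $w^{1/2}Tw^{1/2}\ge0$ says that, in any representation, $x$ has norm at most $\sigma$ on the closed range of $GwG$.

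For every trace $\tau$ we have $\alpha\, d_\tau((t-\alpha)_+)\le\tau(t)=\tau(w)\le d_\tau(w)$. Hence $(t-\alpha)_+\precsim GwG$. Let $0\le g\le1$ be continuous, zero on $[0,3\alpha/2]$ and one on $[2\alpha,\infty)$. By \ref{facts}(i) there is a row $k=(k_0,\dots,k_m)$ over $\her(f)$ with
\[
kk^*=4\sigma^2g(t),\qquad k^*k\in\her(GwG).
\]

Suppose that $\tau$ is bounded and $\pi_\tau(x+k)=0$. Then $\pi_\tau(x)$ is supported on the closed range of $\pi_\tau(GwG)$, so $\|\pi_\tau(k)\|=\|\pi_\tau(x)\|\le\sigma$. This forces $\|\pi_\tau(t)\|\le2\alpha$. As $c$ acts as a unit on $\her(f)$, we get $\tau(t)\le2\alpha\tau(c)$ and $\tau(xx^*)=\tau(kk^*)\le\sigma^2\tau(c)$. Therefore
\[
2\alpha\tau(c)\ge\tau(w)\ge\tau(T)\ge(m+1)\tau(f^2)-\tau(c).
\]
Since $m+1\ge2(2\alpha+1)$, this gives $2\tau(f^2)\le\tau(c)$.
\end{proof}

\begin{prop}\label{thin-comp}
Suppose that $A$ is nowhere scattered and has comparison with constant $\alpha$. Then for all $b\in A_+$ and $\eta>0$, the ideal generated by $b$ is $\eta$-thin relative to $[b]$.
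\end{prop}

\begin{proof}
Let $B=\her(b)$, and let $\mathcal T$ be the compact metrizable set of traces on $B$ of norm at most one. Its nonzero extreme points are the extremal tracial states; call this set $\partial$. As $B$ has no finite-dimensional irreducible representations, $\pi_\tau$ is a factor representation of type $\mathrm{II}_1$ for each $\tau\in\partial$. Fix an integer $m\ge4\alpha+1$.

\emph{Step 1.} Let $V$ be a closed real subspace of $B_{\mathrm{sa}}$. Suppose that each $\tau\in\partial$ admits an $m$-frame with $2\tau(f^2)>\tau(c)$ whose perturbations lie in $V$. We claim that some $h\in V$ satisfies $\tau(h^2)>0$ for all $\tau\in\partial$.

The condition $2\tau(f^2)>\tau(c)$ is open in $\tau$. So $\partial$ is covered by countably many compact sets $\mathcal T_j\subset\mathcal T$, on each of which it holds for a single frame. The set $\{h\in V:\min_{\tau\in\mathcal T_j}\tau(h^2)>0\}$ is open in $V$. It is dense by \ref{tracial-position} and \eqref{coordinates}. The claim follows from Baire's theorem.

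\emph{Step 2.} Let $V$ consist of the self-adjoint elements on which all bounded traces vanish. It contains the perturbations of every frame, so by \ref{frames} Step 1 applies. We obtain $h$ with $\tau(h_+)=\tau(h_-)>0$ for all $\tau\in\partial$.

By \ref{frames} with $p=h_+$ and $q=h_-$, Step 1 then also applies to the space $\{d+d^*:d\in\overline{h_+Bh_-}\}$. This gives $d$ with $d^2=0$ and $\tau(d^*d)>0$ for all $\tau\in\partial$. The traces in $\mathcal T$ which vanish on $d^*d$ form a closed face, and by the Krein--Milman theorem this face is $\{0\}$. Moreover, $2[d^*d]=[d^*d+dd^*]\le[b]$.

Repeating the argument in $\her(d^*d)$, we find for every $j$ an element $e_j\in B_+$ such that $2^j[e_j]\le[b]$ and no nonzero bounded trace on $B$ vanishes on $e_j$.

\emph{Step 3.} Let $\eps>0$, and fix $j$ with $2^{-j}\le\eta/2$. Let $(u_i)$ be an increasing approximate unit of the ideal $J\subset B$ generated by $e_j$, and put $b_i=b^{1/2}(1-u_i)b^{1/2}$. For $\tau\in\mathcal T$, the functional $\lim_i\tau((1-u_i)\,\cdot\,)$ is a bounded trace which vanishes on $J$, so it is zero. By Dini's theorem there is $i$ with $\tau(b_i)\le\eps\eta/2$ for all $\tau\in\mathcal T$.

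Put $e=[e_j]+[(b_i-\eps)_+]$. Since $b-b_i\in J$, we have $[(b-\eps)_+]\le\infty e$. A trace on $A$ with $d_\tau(b)<\infty$ restricts to a trace of norm $d_\tau(b)$ on $B$, so $\hat e(\tau)\le\eta\, d_\tau(b)$ for all $\tau$. This suffices: for positive $r$ in the ideal generated by $b$ and $\delta>0$, there is $\eps>0$ with $[(r-\delta)_+]\le\infty[(b-\eps)_+]$.
\end{proof}

We now show that comparison can be lifted across a sufficiently thin ideal.

\begin{prop}\label{lifting}
For $\alpha\ge1$ and $0<\gamma<1$ there is $\eta>0$ with the following property. Suppose that $A$ has comparison with constant $\alpha$, and that $x=[a]$ and $y=[b]$ satisfy $\hat x\le\gamma\hat y$. Let $I$ be an ideal such that
\begin{enumerate}
\item[(a)] $I$ is $\eta$-thin relative to $y$;
\item[(b)] $\rk_\pi y<\infty$ for every irreducible $\pi$ with $\pi(I)=0$;
\item[(c)] the images of $a$ and $b$ in $A/I$ satisfy $\bar a\precsim\bar b$.
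\end{enumerate}
Then $x\le y$.
\end{prop}

\begin{proof}
Choose $\delta>0$, $R\in\N$ and $\eta$ such that
\begin{equation}\label{constants}
2\alpha\delta\le1-\gamma-2\delta,\qquad R\ge2/\delta^2,\qquad2R\eta=\delta .
\end{equation}
Let $\eps>0$ and $x'\ll[(a-3\eps)_+]$. It suffices to show that $x'\le y$. Put $a_0=(a-2\eps)_+$.

\emph{Step 1. There are $b_0\in A_+$ and $s\in\Cu(A)$ with}
\begin{equation}\label{reserve}
[b_0]+s\le y,\qquad(\bar a-\eps)_+\precsim\bar b_0,\qquad[a_0]\le\infty s .
\end{equation}

In $A/I$ write $(\bar a-\eps/2)_+=v^*v$ with $vv^*\in\her(\bar b)$, and put $\bar f=\min\{1,2vv^*/\eps\}$. Then $\bar f\precsim\bar a$, and $(\bar a-\eps)_+\precsim(\bar f-t)_+$ for all $0<t<1$. Lift $\bar f$ to a positive contraction $f_0\in B:=\her(b)$. Let $k$ be a strictly positive contraction in $B\cap I$. Then $f=f_0^{1/2}(1-k)f_0^{1/2}$ is another lift of $\bar f$.

No irreducible representation $\pi$ of $B$ has $\pi(f)=1$. Indeed, this would force $\pi(f_0)=1$ and $\pi(k)=0$, so that $\pi$ comes from $A/I$. By (b) it would be finite-dimensional, and $\bar f\precsim\bar a$ would give $\rank\pi(f)\le\gamma\dim\pi$, a contradiction.

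Consequently the ideals generated by $s_t=(t-f)_+b(t-f)_+$ increase, as $t\uparrow1$, to the ideal generated by $b$. Since $[a_0]\ll x\le\infty y$, we have $[a_0]\le\infty[s_t]$ for some $0<t<1$. Take $s=[s_t]$ and $b_0=(f-t)_+$, which is orthogonal to $s_t$.

\emph{Step 2. We have $a_0=w+r_0$, where $w\ge0$, $w\precsim b_0$ and $r_0\in I_+$.}

By \eqref{reserve} and \ref{facts}(i), there is $z\in A$ such that the image of $z^*b_0z$ in $A/I$ is a contraction acting as a unit on $\bar a_0$. Put $w=a_0^{1/2}\min\{1,z^*b_0z\}\,a_0^{1/2}$ and $r_0=a_0-w$.

\emph{Step 3. There are $x_0,\dots,x_{R+1}\in\Cu(A)$ with $x_0\le[b_0]$, $x_0\le[a_0]$ and}
\begin{equation}\label{pieces}
x'\ll\sum_{j=0}^{R+1}x_j,\qquad\sum_{j=0}^{R+1}\hat x_j\le(\gamma+2\delta)\hat y,\qquad\hat x_j\le\delta\hat y\ \text{ for }j\ge1 .
\end{equation}

Let $0\le g\le1$ be continuous, zero on $[0,\eps/2]$ and one on $[\eps,\infty)$. Suppose that $1\le j\le R$ and that a positive $r_{j-1}\in I\cap\her(a_0)$ has been constructed. By (a) and \ref{ranks}, there are $z_j'\ll z_j$ with
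\[
\hat z_j(\tau)\le\delta\,\tau(g(r_{j-1}))\le\hat z_j'(\tau)+2\eta\hat y(\tau).
\]
Since $\alpha\delta\le1$, comparison gives $z_j\le[r_{j-1}]$. By \ref{facts}(i) and functional calculus, there are positive contractions $q_j',q_j\in\her(r_{j-1})$ with $q_jq_j'=q_j'$, $z_j'\le[q_j']$ and $[q_j]\le z_j$. Thus
\begin{equation}\label{fringe}
d_\tau(q_j)\le\delta\,\tau(g(r_{j-1}))\le d_\tau(q_j')+2\eta\hat y(\tau).
\end{equation}
Put $r_j=(1-q_j)r_{j-1}(1-q_j)\in\her(r_{j-1})$.

With $P=(1-q_R)\cdots(1-q_1)$ we have $Pa_0P^*=PwP^*+r_R$. Define
\[
x_0=[PwP^*],\qquad x_j=[q_j]\quad(1\le j\le R),\qquad x_{R+1}=[(r_R-\eps)_+].
\]
Clearly $x_0\le[w]$, and $[w]$ lies below both $[b_0]$ and $[a_0]$. For positive $c$ and a positive contraction $q$, the identity $c=c^{1/2}(1-q)^2c^{1/2}+c^{1/2}(2q-q^2)c^{1/2}$ and \ref{facts}(ii) give
\begin{equation}\label{cut}
[((1-q)c(1-q)-\eps)_+]\le[(c-\eps)_+]\le[((1-q)c(1-q)-\eps)_+]+[q].
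\end{equation}
Applying the second inequality $R$ times, and then \ref{facts}(ii) to $Pa_0P^*$, we obtain $[(a_0-\eps)_+]\le\sum_jx_j$. This proves the first part of \eqref{pieces}.

We have $q_j'r_j=0$, and $q_l,q_l'\in\her(r_j)$ for $l>j$. So the $q_j'$ are pairwise orthogonal, and $q_j'P=q_j'(1-q_j)\cdots(1-q_1)=0$. The $q_j'$ and $PwP^*$ all lie in $\her(a_0)$, whence
\begin{equation}\label{orthogonal}
x_0+[q_1']+\dots+[q_R']\le x .
\end{equation}
For $1\le j\le R$, \eqref{fringe} gives $\hat x_j\le\delta\hat x\le\delta\hat y$. The first inequality of \eqref{cut} gives $x_{R+1}\le[(r_{j-1}-\eps)_+]$, so $\hat x_{R+1}(\tau)\le\tau(g(r_{j-1}))$. Summing \eqref{fringe} over $j$ and using \eqref{orthogonal} and \eqref{constants}, we find
\[
R\delta\,\hat x_{R+1}\le\hat x+\delta\hat y\le2\hat y,\qquad\sum_{j=0}^R\hat x_j\le\hat x+\delta\hat y\le(\gamma+\delta)\hat y .
\]
The first estimate gives $\hat x_{R+1}\le\delta\hat y$, and \eqref{pieces} follows.

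\emph{Step 4.} Choose $x_j'\ll x_j$ with $x'\le\sum_jx_j'$. For $0\le j\le R+1$ we construct $y_j$ and $M_j\in\N$ with
\[
x_0'+\dots+x_j'+y_j\le y\le x_0+\dots+x_j+y_j,\qquad y\le M_jy_j .
\]
By \eqref{reserve} we have $x_0+s\le y$ and $x_0\le\infty s$, so \ref{subtract} provides $y_0$. Suppose that $y_{j-1}$ has been found. The last assertion of \ref{subtract}, together with \eqref{pieces} and \eqref{constants}, shows that
\[
\hat y_{j-1}\ge(1-\gamma-2\delta)\hat y\ge2\alpha\hat x_j .
\]
Hence $x_j+x_j\le y_{j-1}$, and \ref{subtract} applied to this inequality provides $y_j$. For $j=R+1$ we conclude that $x'\le\sum_jx_j'\le y$.
\end{proof}

\section{The main result}\label{result}

\noindent
We now prove Theorem~\ref{introA} and derive the other results stated in the introduction.

\begin{thm}\label{main}
Let $A$ be separable with $\dimnuc A\le n<\infty$, and let $x,y\in\Cu(A)$. Suppose that $\hat x\le\gamma\hat y$ for some $0<\gamma<1$, and that $\rk_\pi x+\lfloor n/2\rfloor\le\rk_\pi y$ for every irreducible $\pi$ with $\rk_\pi x\ne0$. Then $x\le y$.
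\end{thm}

\begin{proof}
We may assume that $A$ is stable. Write $x=[a]$ and $y=[b]$. By \ref{coarse}, $A$ has comparison with a constant $\alpha$. Take $\eta$ from \ref{lifting}, and choose an integer $N\ge(n+1)/\eta$. The set $\{\pi:\rk_\pi y<N\}$ is closed in the spectrum of $A$, so it is the spectrum of a quotient $A/I$.

Condition (a) of \ref{lifting} holds by \ref{thin-dim}, and (b) holds by construction. As $\rk_\pi x\le\rk_\pi y$, the irreducible representations of $D=\her(\bar a+\bar b)\subset A/I$ have dimension less than $2N$. Since $\dimnuc D\le n$, Proposition~\ref{subhom} gives (c). Hence $x\le y$.
\end{proof}

For unital exact $A$, the radius of comparison $\rc(A)$ is the infimum of the numbers $r>0$ such that $\hat x+r\widehat{[\be]}\le\hat y$ implies $x\le y$; see \cite{BRTTW}.

\begin{cor}\label{optimal}
Let $A$ be separable with $\dimnuc A\le n<\infty$.
\begin{enumerate}
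\item[(i)] $A$ has $\lfloor n/4\rfloor$-comparison.
\item[(ii)] If $A$ is unital and has no irreducible representation of dimension less than $k$, then $\rc(A)\le\max\{\lfloor n/2\rfloor-1,0\}/k$.
\end{enumerate}
For every $n\ge4$ and every $k$, these bounds and the gap in Theorem~\ref{main} are optimal.
\end{cor}

\begin{proof}
(i) Let $m=\lfloor n/4\rfloor$, let $x,y_0,\dots,y_m$ be as in \ref{def-comp}, and put $y=\sum_iy_i$. The tracial hypothesis of \ref{main} is clear. Suppose that $r=\rk_\pi x\ge1$ and $\rk_\pi y<\infty$. Then $\rk_\pi y_i\ge r+1$ for all $i$, so $\rk_\pi y-r\ge2m+1\ge\lfloor n/2\rfloor$.

(ii) Let $r$ exceed the stated bound, and suppose that $\hat x+r\widehat{[\be]}\le\hat y$. If $x'\ll x$, then $x'\le M[\be]$ for some $M$, so $(1+r/M)\hat x'\le\hat y$. If $\rk_\pi y$ is finite, the integer $\rk_\pi y-\rk_\pi x'$ is at least $rk>\lfloor n/2\rfloor-1$. Hence $x'\le y$ by \ref{main}.

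For optimality let $d=\lfloor n/2\rfloor\ge2$ and $X=(S^2)^d$, with Hopf bundles $H_1,\dots,H_d$. Their sum has nonzero Euler class, so it does not dominate the class $x$ of the trivial line bundle. Thus a gap of $d-1$ is insufficient, and $\rc(C(X,M_k))\ge(d-1)/k$. By \ref{facts}(iv), the classes $y_i=[H_{2i+1}\oplus H_{2i+2}]$ for $0\le i<m$ show that $C(X)$ does not have $(m-1)$-comparison.
\end{proof}

Together with \ref{superlinear}, the next result proves Theorem~\ref{introB}.

\begin{thm}\label{cfp-thm}
Let $A$ be a separable $C^*$-algebra with linear dimension growth. Then $A\otimes\Kh$ has the corona factorization property.
\end{thm}

\begin{proof}
Let $(x_i)$, $(y_i)$, $m$ and $x'$ be as in \ref{criterion}. Write $x_1=[v]$, and choose $0<\eps<1/2$ with $x'\le[(v-2\eps)_+]$. For a large multiple $a$ of a strictly positive element of $A$, there is $M$ with
\[
[(v-\eps/2)_+]\le M[(a-1)_+].
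\]
Take $u$ and $C$ from \ref{growth}. Since $(x_i)$ is full, there are $t$ and $L$ such that $[v]+C[(u-1/2)_+]\le Ly_i$ for all $i\ge t$. With $[b]=y_t+\dots+y_{t+2L-1}$, this gives
\[
2L\big([v]+C[(u-1/2)_+]\big)\le L[b].
\]

Apply \ref{facts}(v) to the two displayed inequalities. We obtain $\delta>0$, a subalgebra $B$ with elements $a',u'$ as in \ref{growth}, and $v',b'\in(B\otimes\Kh)_+$ with $\|v-v'\|<\eps$ and $\|b-b'\|<\delta$. They can be chosen so that the classes $x=[(v'-\eps)_+]$ and $y=[(b'-\delta)_+]$ satisfy, in $\Cu(B)$,
\[
x\le M[(a'-1)_+],\qquad2L\big(x+C[(u'-1)_+]\big)\le Ly .
\]
In particular, $2\hat x\le\hat y$. If $\pi$ is an irreducible representation of $B$ with $\rk_\pi x\ne0$, then $\|\pi(a')\|>1$, and so
\[
\rk_\pi y\ge\rk_\pi x+C\rank\pi((u'-1)_+)\ge\rk_\pi x+\dimnuc B .
\]
Theorem~\ref{main} gives $x\le y$. In $\Cu(A)$ we conclude that $x'\le x\le y\le[b]$, as required.
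\end{proof}

Recall that $A$ has \emph{locally finite nuclear dimension} if it is locally approximated by subalgebras of finite nuclear dimension, with no bound on the dimensions.

\begin{cor}\label{dichotomy}
A separable, simple and unital $C^*$-algebra $A$ with locally finite nuclear dimension and no tracial state is purely infinite. In particular, the simple unital nuclear algebra of \cite{Ror1}, which contains an infinite and a nonzero finite projection, does not have locally finite nuclear dimension.
\end{cor}

\begin{proof}
Let $b\in A_+$ be nonzero. Every nonzero trace is infinite on $[b]$, and $A$ is nuclear. So $(k+1)[\be]\le k[b]$ for some $k$, by \ref{facts}(iv). Adjoining the unit to a subalgebra preserves finite nuclear dimension. Hence \ref{facts}(v) gives a unital subalgebra $B$ of finite nuclear dimension and $b'\in B_+$ such that $b'\precsim b$ in $A$ and $(k+1)[\be]\le k[b']$ in $\Cu(B)$.

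For every irreducible representation $\pi$ of $B$ we get $(k+1)\dim\pi\le k\rank\pi(b')\le k\dim\pi$. So $\pi(b')$ has infinite rank. Theorem~\ref{main} now gives $\be\precsim b'\precsim b$.
\end{proof}

We turn to Theorem~\ref{introC}. By \ref{facts}(iv), an exact algebra with almost unperforated Cuntz semigroup has comparison with constant $2$. So the first part of that theorem is contained in the following.

\begin{thm}\label{pure}
Let $A$ be separable and nowhere scattered, and suppose that $A$ has comparison with some constant. Then $\hat x\le\gamma\hat y$ with $0<\gamma<1$ implies $x\le y$; in particular, $\Cu(A)$ is almost unperforated. Moreover, for all $x\in\Cu(A)$ and $k\ge1$ there is $z$ with $kz\le x\le(k+1)z$.
\end{thm}

\begin{proof}
Nowhere scatteredness passes to $A\otimes\Kh$ \cite{TV1}, so we may assume that $A$ is stable. For the first assertion, apply \ref{lifting} to the ideal $I$ generated by $y$. Condition (a) is \ref{thin-comp}. Conditions (b) and (c) hold because $x$ and $y$ vanish modulo $I$.

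Now let $x=[a]$ and $x_i=[(a-8^{-i})_+]$. Choose numbers $\frac1{k+1}<\lambda_1<\lambda_2<\dots<\frac1k$. Let $0\le g_i\le1$ be continuous, zero on $[0,8^{-i}/2]$ and one on $[8^{-i},\infty)$. By \ref{thin-comp} there is $e_i$ with
\[
[(a-8^{-i}/4)_+]\le\infty e_i,\qquad2\hat e_i\le(\lambda_{2i+1}-\lambda_{2i})\hat x_{i+1}.
\]
Apply \ref{ranks} to $\lambda_{2i}g_i$ and add $2e_i$ to the resulting class. This gives $z_i$ with
\[
\lambda_{2i}\hat x_i\le\hat z_i\le\lambda_{2i+1}\hat x_{i+1}.
\]
By the first assertion, $z_i\le z_{i+1}$, $kz_i\le x$ and $x_i\le(k+1)z_i$. Take $z=\sup_iz_i$.
\end{proof}

\begin{cor}\label{TW}
For a separable, nuclear and nowhere scattered $C^*$-algebra $A$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\dimnuc A<\infty$;
\item[(ii)] $\Cu(A)$ is almost unperforated;
\item[(iii)] $A\cong A\otimes\Zh$.
\end{enumerate}
\end{cor}

\begin{proof}
Condition (i) implies (ii) by \ref{coarse} and \ref{pure}. By \cite[Theorem~1.2]{OAI1}, a separable nuclear algebra is $\Zh$-stable if its Cuntz semigroup is almost unperforated and has the divisibility property stated in \ref{pure}. So \ref{pure} shows that (ii) implies (iii). Finally, $\dimnuc(A\otimes\Zh)\le1$ for every separable nuclear $A$ by \cite{OAI2}, so (iii) implies (i).
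\end{proof}

We close with an example which shows that general position does require a hypothesis on dimension or comparison. Recall that the Global Glimm Property provides every unital algebra with a full square-zero element, and hence with two orthogonal full positive elements. The Global Glimm Problem \cite{TV2} asks whether all nowhere scattered algebras have this property. The example gives a negative answer.

\begin{exa}\label{glimm}
\emph{There is a separable, unital, nuclear and nowhere scattered $C^*$-algebra which does not contain two orthogonal full positive elements.}

Let $Y_j=S^{2^{j-1}}$. Let $(\mathbb Z/2)^2$ act on $Y_{2k-1}\times Y_{2k}$ by the two antipodal maps, and on $M_2$ by conjugation with two distinct Pauli matrices. The fixed point algebra $A_k\subset C(Y_{2k-1}\times Y_{2k},M_2)$ is $2$-homogeneous, since the action on the base is free. Put $A=\bigotimes_{k\ge1}A_k$. An irreducible representation of $A$ is scalar on the centre of each $A_k$, so its image is the CAR algebra. Hence $A$ is nowhere scattered.

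Suppose that $a,b\in A_+$ are orthogonal and full. Then there is $\delta>0$ such that $a-b$ has distance at least $\delta$ from the scalars in every nonzero quotient. Approximating, we find $k$ and a self-adjoint $h\in A_1\otimes\dots\otimes A_k$ which is nonscalar at every point of $Y_1\times\dots\times Y_{2k}$.

Expand $h$ in tensor products of Pauli matrices. The $4^k-1$ products other than the identity transform according to the nontrivial characters of $(\mathbb Z/2)^{2k}$, each character occurring once. Their coefficients therefore form a nowhere vanishing section of the sum of the corresponding real line bundles over $\prod_{j\le2k}\mathbb{RP}^{2^{j-1}}$. This contradicts a theorem of Borsuk--Ulam type, see \cite{Gut}. Explicitly, let $t_j$ generate the mod $2$ cohomology of the $j$th factor. By Moore's determinant formula, the top Stiefel--Whitney class of the sum is
\[
\prod_{0\ne\chi\in\mathbb F_2^{2k}}\ \sum_j\chi_jt_j=\det\big(t_j^{2^{i-1}}\big)_{i,j=1}^{2k}=\prod_jt_j^{2^{j-1}}\ne0 .
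\]
The other terms of the determinant vanish because $t_j^{2^{j-1}+1}=0$.
\end{exa}

\end{document}
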